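\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}^{2}}
\newcommand{\D}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Ancient Navier-Stokes flows past an obstacle in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 35B53, 76D05}
\keywords{Navier-Stokes equations, bounded solutions, exterior problem, Liouville theorem}

\begin{abstract}
We prove a Liouville theorem for the Navier-Stokes equations in a plane exterior domain with the non-slip boundary condition. At small Reynolds numbers, every bounded ancient solution which stays near a non-zero constant outside some disk, and is not accelerated at infinity, is a stationary solution of Finn and Smith. The solution may be of any size, and neither an energy condition nor a decay rate is assumed.
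\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R$ be an exterior domain with smooth boundary. We study solutions of the Navier-Stokes equations which exist for all negative times:
\begin{equation}\label{NS}
\begin{aligned}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p&=0\quad\text{in }\Omega\times(-\infty,0),\\
\D u&=0\quad\text{in }\Omega\times(-\infty,0),\\
u&=0\quad\text{on }\partial\Omega\times(-\infty,0).
\end{aligned}
\end{equation}
For bounded initial data the exterior problem is locally solvable \cite{A1}, and in two dimensions it is globally solvable \cite{A2}, \cite{MS}. Little is known about the large time behavior of these solutions, since their energy is infinite. Limits of their time translations solve \eqref{NS}, so one would like to classify bounded solutions of \eqref{NS}. In the whole plane such solutions are constant in space \cite{KNSS}. The proof rests on the maximum principle for the vorticity, which gives no control of the vorticity created at a non-slip boundary.

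The purpose of this paper is to give such a classification for slow flows past an obstacle. We call a solution $u$ of \eqref{NS} a \emph{bounded ancient solution} if $u$, $\nabla u$, $\nabla^2u$ and $\partial_tu$ belong to $L^\infty(\Omega\times(-\infty,0))$. We extend $u$ by zero to the obstacle $\Ob=\R\setminus\Omega$ and place the origin in the interior of $\Ob$. Let $B_R$ be the disk of radius $R$ about the origin and $(u)_R$ the average of $u$ over $B_R$. We exclude an acceleration of the fluid at space infinity by the condition
\begin{equation}\label{N}
\lim_{R\to\infty}\big(u(t)-u(s)\big)_R=0\quad\text{for } s,t<0.
\end{equation}
Our main result is the following:

\begin{thm}\label{main}
There exist an absolute constant $\kappa>0$ and a constant $\lambda_0=\lambda_0(\Omega)>0$ with the following property. Let $u$ be a bounded ancient solution satisfying \eqref{N} and
\begin{equation}\label{close}
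|u(x,t)-b|\le\kappa|b|\quad\text{for }|x|\ge\rho,\ t<0,
\end{equation}
with some $\rho>0$ and some $b\in\R$ such that $0<|b|\le\lambda_0$. Then $u$ is independent of $t$, has a finite Dirichlet integral, and converges uniformly to a constant $u_\infty$ as $|x|\to\infty$. Moreover, $u$ is uniquely determined by $u_\infty$.
\end{thm}

The constant $\lambda_0$ depends neither on $\rho$ nor on the bounds for $u$. Thus, inside a disk of arbitrary radius, the flow is allowed to be arbitrarily strong. Theorem \ref{main} implies:

\begin{cor}\label{cor}
Let $0<|u_\infty|\le\lambda_0$. Let $u$ solve the equations \eqref{NS} in $\Omega\times(0,\infty)$, with $u$, $\nabla u$, $\nabla^2u$, $\partial_tu$ bounded for $t\ge1$. If
\begin{equation}\label{fw}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{|x|\ge R}|u(x,t)-u_\infty|=0,
\end{equation}
then $u(t)$ converges in $L^\infty(\Omega)$, as $t\to\infty$, to the stationary solution with the limit $u_\infty$.
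\end{cor}

\begin{rems}
(i) (Stationary solutions) Finn and Smith \cite{FS2} constructed stationary solutions for small $u_\infty\ne0$. By the uniqueness assertion, these are the solutions appearing in Theorem \ref{main}. Korobkov and Ren \cite{KR} proved that they are unique among all stationary solutions with finite Dirichlet integral. That theorem is contained in Theorem \ref{main}, and our proof of it does not use the Bernoulli function.

\noindent
(ii) (Time-dependent flows) Theorem \ref{main} excludes time-periodic, almost periodic and all other non-stationary bounded motions with a small non-zero uniform limit at space infinity, whatever their amplitude. For small time-periodic flows past a moving cylinder, see \cite{G13}. Stability of the Finn-Smith solution for small localized disturbances is proved in \cite{M}.

\noindent
(iii) (The condition \eqref{N}) It holds if $u$ is stationary, or if $u$ has a limit at infinity which is independent of $t$. It also holds if $p=o(|x|)$, as is seen by integrating \eqref{NS} over $\Omega\cap B_R$.

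\noindent
(iv) (What is not proved) The existence of a mean velocity at infinity holds at every Reynolds number (Theorem \ref{limit}), but the classification requires a small non-zero stream. We do not settle Leray's existence problem for large $u_\infty$, or the Liouville problem for $u_\infty=0$ going back to \cite{Am}. In Corollary \ref{cor}, the boundedness and \eqref{fw} are assumptions on the solution.
\end{rems}

Liouville theorems for the Stokes equations with the non-slip condition are proved in \cite{JSS}, \cite{A3}. For the nonlinear equations in a half plane, see \cite{GHM}, where a sign of the vorticity and a decay in time are assumed, and \cite{Se}, where the energy is bounded. We are not aware of an earlier nonlinear result in an exterior domain without such assumptions.

Our proof uses the transport by the stream. The energy near the obstacle is swept out of $B_R$ in a time of order $R$, so it should not exceed the work done by the obstacle in that time. If this energy is small compared with $R$, the nonlinear flux is smaller than the flux by the stream. Several tools are borrowed: a monotone weight as in Kato's smoothing estimate \cite{K}, an iteration over scales as in \cite{CKN}, and the separation of a harmonic part of the pressure as in \cite{W}. For stationary flows, exponential decay of the vorticity outside the wake is classical \cite{Gal}, a logarithmic cut-off is used in \cite{KR}, and a cubic term is absorbed by the transport term in \cite{Z}.

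The paper is organized as follows. In Section 2, we show that the vorticity is confined to a downstream cone, and deduce that $u$ has a mean velocity $u_\infty$. The constants there depend on $u$. In Section 3, we prove a local energy estimate with absolute constants. In Section 4, we apply it twice. We first show that the radius $\rho$ can be halved until it reaches the viscous length $1/|u_\infty|$. We then compare $u$ with a stationary solution, which is constructed in Appendix A.

\section{A limit at space infinity}

In this section the size of $b$ is arbitrary. We write $\|\cdot\|_R$ and $\|\cdot\|$ for the norms of $L^2(B_R)$ and $L^2(\R)$, and set
\[
E_v(R)=\sup_{t<0}\|v(t)\|_R^2+\sup_{t<0}\int_{t-R}^t\|\nabla v\|_R^2\dd s .
\]
The letters $C$, $c$ denote absolute positive constants, and $C_u$ denotes constants depending on $u$. We fix a smooth, radial, non-increasing function $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Let $\nabla^\perp=(-\partial_2,\partial_1)$. For a solenoidal field $\varphi$ on a disk about the origin, $\psi_\varphi$ is defined by $\nabla^\perp\psi_\varphi=\varphi$ and $\psi_\varphi(0)=0$. The goal of this section is:

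\begin{thm}\label{limit}
There exists an absolute constant $\kappa_0\in(0,1/60]$ with the following property. If a bounded ancient solution satisfies \eqref{N} and \eqref{close} with $b\neq0$ and $\kappa\le\kappa_0$, then there is a constant $u_\infty$ such that $|u_\infty-b|\le\kappa|b|$ and
\[
E_{u-u_\infty}(R)\le C_uR\log R\quad\text{for }R\ge2 .
\]
\end{thm}

\subsection{Confinement of the vorticity}

\begin{lem}\label{vort}
Let $u$ be a bounded ancient solution with $|u-e_1|\le1/20$ for $|x|\ge\rho$. Then $\omega=\curl u$ satisfies
\begin{equation}\label{cone}
|\omega|+|\nabla\omega|\le C\min\big\{1,\ e^{\rho/3+x_1/8-|x_2|/4}\big\}\quad\text{for }|x|\ge\rho+2 .
\end{equation}
\end{lem}

\begin{proof}
By the interior estimates for bounded solutions, each spatial derivative of $u$ is bounded by an absolute constant for $|x|\ge\rho+1$. So is $\partial_t\omega$, since
\begin{equation}\label{veq}
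\partial_t\omega-\Delta\omega+u\cdot\nabla\omega=0 .
\end{equation}
Let $|x_n|\to\infty$ and $t_n<0$. Along a subsequence, $u(x+x_n,t+t_n)$ converges weakly-star and its vorticity converges locally uniformly in $\R\times(-\infty,0]$. The limit satisfies \eqref{veq}, so it is a bounded weak solution in $\R\times(-\infty,0)$. Such a solution is independent of $x$ \cite[Theorem 5.1]{KNSS}. Hence $\omega\to0$ as $|x|\to\infty$, uniformly in $t$.

For $\xi=(1/8,\pm1/4)$ we have $|\xi|<1/3$ and $u\cdot\xi-|\xi|^2\ge c$. Thus $\phi=Ce^{\rho/3+\xi\cdot x}$ is a strict supersolution of \eqref{veq}, and $|\omega|\le\phi$ on $|x|=\rho+1$. Given $\eta>0$, take any $L$ so large that $|\omega|\le\eta$ on $|x|=L$. For $t_0<0$ and small $\tau>0$, the function $\pm\omega-\phi-\eta+\tau(t-t_0)$ is a subsolution in $\{\rho+1<|x|<L,\ t\le t_0\}$. It is non-positive on the lateral boundary and for very negative $t$, hence at $t=t_0$. Therefore $|\omega|\le\phi$. The bound for $\nabla\omega$ follows from the interior estimate for \eqref{veq}.
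\end{proof}

\subsection{Decay of the oscillation}
We follow a disk of radius $R$ which arrives from upstream, where the flow is almost irrotational.

\begin{proof}[Proof of Theorem \ref{limit}]
By scaling and rotation we may assume $b=e_1$ and $\rho\ge1$. The field $a=u-\nabla^\perp(\chi(x/\rho)\psi_{u-e_1})$ equals $e_1$ in $B_\rho$ and $u$ outside $B_{2\rho}$. With $\beta=a-e_1$, it solves
\[
\partial_ta+\partial_1a-\Delta a+\beta\cdot\nabla a+\nabla\pi=S\quad\text{in }\R\times(-\infty,0),
\]
where $S$ is bounded and supported in $B_{2\rho}$. Set $A(R)=\sup_t\|a-(a)_R\|_R$.

Fix $R\ge2\rho$ and $t_0<0$, and write $A=A(5R)$. For $t_0-3R\le t\le t_0$ set
\[
\theta=\chi\Big(\frac{x-(t-t_0)e_1}{R}\Big),\quad \alpha=\curl a,\quad \varphi=(\Delta-R^{-2})^{-1}(\theta\alpha),
\]
and $e=\|\nabla\varphi\|^2+R^{-2}\|\varphi\|^2$. The support of $\theta$ lies in $B_{5R}$, and at $t=t_0-3R$ it lies in $\{x_1\le-R\}$. Hence $e(t_0-3R)\le C_u$ by \eqref{cone}.

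Write $a'=a-(a)_{5R}=\nabla^\perp\psi$ with $(\psi)_{5R}=0$, so that $\|\psi\|_{5R}\le CRA$. The function $g=\varphi-\theta\psi$ solves
\[
(\Delta-R^{-2})g=R^{-2}\theta\psi-2\nabla\theta\cdot\nabla\psi-\psi\Delta\theta .
\]
It follows that
\begin{equation}\label{g}
R\|\nabla^2g\|+\|\nabla g\|+R^{-1}\|g\|+\|\nabla\varphi\|+R^{-1}\|\varphi\|\le CA .
\end{equation}
Let $\Psi=\nabla^\perp(\theta\varphi)$. Since $(\partial_t+\partial_1)\theta=0$ and $\int\partial_1(\theta\alpha)\varphi\dd x=0$, we have
\[
\frac12e'=\int(\partial_ta+\partial_1a)\cdot\Psi
=-\int\alpha\Delta(\theta\varphi)-\int(\beta\cdot\nabla a')\cdot\Psi+\int S\cdot\Psi .
\]
We estimate the three terms by using \eqref{g}. First,
\[
\int\alpha\Delta(\theta\varphi)=\int\theta\alpha\Delta\varphi-\int\nabla\psi\cdot\nabla(2\nabla\theta\cdot\nabla\varphi+\varphi\Delta\theta)\ge\frac12\|\nabla^2\varphi\|^2-\frac{CA^2}{R^2}.
\]
Second, $\Psi=\theta^2a'+\Psi_1$, where $\Psi_1=\psi\nabla^\perp\theta^2+\nabla^\perp(\theta g)$ satisfies $\|\nabla\Psi_1\|\le CA/R$. Integration by parts gives
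\[
\Big|\int(\beta\cdot\nabla a')\cdot\Psi\Big|\le\frac{CA}{R}\big\||\beta||a'|\big\|_{5R}\le\frac{CA}{R}(\kappa A+C_u).
\]
Third, $\Psi$ is supported in $B_{5R}$, so
\[
\Big|\int S\cdot\Psi\Big|\le C_u\sqrt{\log R}\,\|\nabla\Psi\|\le C_u\sqrt{\log R}\,\big(\|\nabla^2\varphi\|+A/R\big).
\]
Integrating in time, we obtain
\begin{equation}\label{e}
e(t_0)+\int_{t_0-3R}^{t_0}\|\nabla^2\varphi\|^2\dd t\le C(\kappa+R^{-1})A^2+C_uR\log R .
\end{equation}

In $B_R$ at $t=t_0$, we have $a'=\nabla^\perp\varphi-\nabla^\perp g$ and $\Delta g=R^{-2}\varphi$. By \eqref{g} and elliptic regularity, $\|\nabla^2g\|_{L^4(B_{R/2})}\le CR^{-3/2}A$. The Poincar\'e inequality and \eqref{e} yield, for $\tau\le1/2$,
\[
A(\tau R)^2\le C_1(\tau^3+\kappa+R^{-1})A(5R)^2+C_uR\log R
\]
with an absolute constant $C_1$. Fix $\tau$ with $3C_1\tau^3\le(\tau/5)^{5/2}$, and take $\kappa_0\le\tau^3$ and $L=5/\tau$. Then
\[
A(R)^2\le L^{-5/2}A(LR)^2+C_uR\log R
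\]
for all large $R$. Since $A(R)\le C_uR$, iteration gives $A(R)^2\le C_uR\log R$.

Consequently, $(a(t))_R$ converges to some $u_\infty(t)$ with an error at most $C_u(R^{-1}\log R)^{1/2}$. The limit is independent of $t$ by \eqref{N}, and $|u_\infty-e_1|\le\kappa$. Finally, $a'=\nabla^\perp(\varphi-g)$ in $B_{R/2}\times(t_0-R/2,t_0)$, so the bound for the gradient follows from \eqref{g} and \eqref{e}.
\end{proof}

\section{A local energy estimate}

In this section $\Ob\subset B_{1/4}$, $u$ is a bounded ancient solution, and $w=u-e_1$. We consider a solenoidal field $v$ with the same regularity as $u$, vanishing on $\Ob$, such that
\begin{equation}\label{lin}
\partial_tv-\Delta v+u\cdot\nabla v+\nabla q=\D F\quad\text{in }\Omega\times(-\infty,0).
\end{equation}
Here $F$ and $\nabla F$ are bounded and $(\D F)_j=\sum_i\partial_iF_{ij}$. For $f=f(t)\ge0$ we set
\[
\av f_r=\sup_{t<0}\frac1r\int_{t-r}^tf\dd s,\qquad\text{so that}\quad \tfrac12\av f_s\le\av f_r\le\tfrac sr\av f_s\quad\text{for }r\le s .
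\]
Let $\Gamma=\{x_1\le|x_2|\}$.

\begin{prop}\label{energy}Let $R\ge8$, $\Lambda\ge0$ and $\Lambda_r=\Lambda(r/R)^{5/8}$. Assume that, for all $r\ge R$,
\begin{gather}
E_w(r)\le r^{5/4},\qquad E_v(r)\le\Lambda_r^2,\qquad r\av{\|F\|_r^2}_r\le\Lambda_r^2,\label{H1}\\
\sup_{t<0}\|\curl v\|_{L^2(\Gamma\setminus B_{r/2})}\le\Lambda r^{-2}.\label{H2}
\end{gather}
Then
\begin{equation}\label{EE}
E_v(R)\le C\Big(\Lambda\av{\|w\otimes v\|_{4R}}_R+R\av{\|F\|_{2R}^2}_R+R^{-1/4}\Lambda^2\Big).
\end{equation}
\end{prop}

We note that the Ladyzhenskaya inequality implies
\begin{equation}\label{cubic}
\av{\|w\otimes v\|_{4R}}_R\le C\big(R^{-1}E_w(4R)\big)^{1/2}\Lambda .
\end{equation}
In the rest of this section we assume \eqref{H1} and \eqref{H2}. We write \eqref{lin} as
\begin{equation}\label{G}
\partial_tv-\Delta v+\partial_1v+\nabla q=\D G,\qquad G=F-w\otimes v,
\end{equation}
and set
\[
m(t)=\|v\|_{L^2(B_2)},\qquad n(t)=m(t)+\|G\|_{L^1(B_2)} .
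\]
We apply the inequality $\|f\|_{L^2(B_2)}^2\le C(\log r\,\|\nabla f\|_r^2+r^{-2}\|f\|_r^2)$ to $v$ and $w$. By \eqref{H1}, for $r\ge R$,
\begin{equation}\label{mn}
\av{m^2}_r\le\frac{C\log r}{r}\Lambda_r^2,\qquad\av n_r\le Cr^{-1/3}\Lambda_r,\qquad\av{\|G\|_{L^1(B_r)}}_r\le Cr^{2/3}\Lambda_r .
\end{equation}
For a field $\varphi$ which is solenoidal in $B_{1/2}$, let $T\varphi=\nabla^\perp(\chi(4x)\psi_\varphi)$. Then $T\varphi$ is supported in $B_{1/2}$ and $\varphi-T\varphi$ vanishes near $\Ob$. Let $N=(2\pi)^{-1}\log|x|$. Sums over $r$ are taken over $r=2^jR$, $j\ge0$.

\subsection{The upstream velocity}

\begin{lem}\label{up}
Let $P=\{x_1\le0,\ R\le|x|\le2R\}$. Then $\|v(t)\|_{L^2(P)}\le CR^{-1/3}\Lambda$ for $t<0$.
\end{lem}

\begin{proof}
Let $\zeta=\curl v$. For $x\in P$ and $k(y)=(\nabla^\perp N)(x-y)$, set
\[
k_0=k\,\chi\Big(\frac{8(x-y)}R\Big),\qquad k_r=k\Big[\chi\Big(\frac{4(x-y)}r\Big)-\chi\Big(\frac{8(x-y)}r\Big)\Big].
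\]
Since $(|v|)_r\to0$ as $r\to\infty$, the Biot-Savart law holds in the form
\[
v(x,t)=\int k_0\zeta\dd y+\sum_r\int k_r\zeta\dd y .
\]
The support of $k_0$ lies in $\Gamma\setminus B_{R/2}$. By \eqref{H2}, the $L^2(P)$-norm of the first term is at most $C\Lambda/R$.

The kernel $k_r$ is supported in $B_{3r}$ and $|\nabla^jk_r|\le Cr^{-1-j}$ for $j\le3$. For each component of $k_r$, set
\[
\Phi(y,s)=\nabla^\perp k_r(y+(t-s)e_1),\qquad t-4r\le s\le t .
\]
We test \eqref{G} with $\Phi-T\Phi$. Since $(\partial_s+\partial_1)\Phi=0$,
\[
\Big|\frac{\mathrm d}{\mathrm ds}\int v\cdot(\Phi-T\Phi)\Big|\le C\big(r^{-3}\|v\|_{7r}+r^{-3}\|G\|_{L^1(B_{7r})}+r^{-2}n\big).
\]
At $s=t-4r$, the translate of $k_r$ is supported in $\{y_1\le-r\}$. Hence $T\Phi=0$ and $|\int v\cdot\Phi|\le C\Lambda r^{-2}$ by \eqref{H2}. At $s=t$, we have $|\int v\cdot T\Phi|\le C\Lambda r^{-2}$. By \eqref{mn} we obtain $|\int k_r\zeta|\le Cr^{-4/3}\Lambda_r$. The sum over $r$ is at most $CR^{-4/3}\Lambda$, which proves the assertion.
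\end{proof}

\subsection{The pressure}
The force on the obstacle contains a time derivative which is not controlled by the energy. We isolate it in a harmonic part of the pressure.

\begin{lem}\label{pr}
For $|x|>3/4$, up to a function of $t$, we have $q=q_0+\partial_th$, where $h$ is harmonic in $x$ and
\begin{gather}
|x||h|+|x|^2|\nabla h|\le Cm,\label{h}\\
\av{\|q_0\|_{L^2(B_{2R}\setminus B_1)}}_R\le C\av{\|w\otimes v\|_{4R}}_R+CR^{-1/4}\Lambda .\label{q0}
\end{gather}
Moreover, $\partial_th$ satisfies \eqref{h} with $\|\partial_tv\|_{L^2(B_2)}$ in place of $m$.
\end{lem}

\begin{proof}
Let $f\in C_c^\infty(\{|x|>3/4\})$ have mean zero, and set $g=N*f$ and $g_L=\chi(x/L)g$. For large $L$ we can write $\Delta g_L=f+\D Z_L$, where $Z_L$ is supported in $\{L\le|x|\le2L\}$ and $\nabla^jZ_L=O(L^{-2-j})$. We test \eqref{G} with $\nabla g_L-Z_L-T\nabla g$, whose divergence is $f$. The terms containing $Z_L$ tend to zero as $L\to\infty$, as distributions in $t$, because $(|v|)_{2L}\to0$. Since $v$ is solenoidal in $\R$, we obtain
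\[
\int qf=\int G:\nabla^2g+\int\big(v\cdot(\Delta+\partial_1)T\nabla g-G:\nabla T\nabla g\big)-\frac{\mathrm d}{\mathrm dt}\int v\cdot T\nabla g .
\]
Thus $q=q_1+q_2+\partial_th$. Here $q_1=\sum_{i,j}\partial_i\partial_jN*G_{ij}$ is defined up to a constant, and, with $Y_x=T[\nabla N(\cdot-x)]$,
\[
q_2(x)=\int\big(v\cdot(\Delta+\partial_1)Y_x-G:\nabla Y_x\big),\qquad h(x)=-\int v\cdot Y_x .
\]
This gives the assertions on $h$, and $|q_2|\le Cn/|x|$. For a suitable choice of the constant, the Calder\'on-Zygmund inequality gives
\[
\|q_1\|_{2R}\le C\|G\|_{4R}+CR^2\sum_rr^{-3}\|G\|_{L^1(B_r)} .
\]
By \eqref{mn}, the average $\av\cdot_R$ of the last term is at most $CR\sum_rr^{-4/3}\Lambda_r\le CR^{-1/3}\Lambda$. Since $\av{\|F\|_{4R}}_R\le CR^{-1/2}\Lambda$ and $\sqrt{\log R}\,\av n_R\le CR^{-1/4}\Lambda$, the function $q_0=q_1+q_2$ satisfies \eqref{q0}.
\end{proof}

\subsection{Transport of the energy}

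\begin{proof}[Proof of Proposition \ref{energy}]
We use the weight
\[
\theta(x)=\chi(x/R)\exp\big(-(1-\chi(x))x_1/R\big).
\]
It equals $1$ on $B_1$, is at least $1/3$ on $B_R$, and is supported in $B_{2R}$. Moreover,
\[
|\nabla\theta|\le\frac CR,\qquad|\nabla^2\theta|\le\frac C{R^2}+\frac CR1_{B_2},\qquad\partial_1\theta\le-\frac\theta R+\frac CR1_{B_2\cup P}.
\]
Multiplying \eqref{lin} by $2\theta v$, we find
\begin{multline}\label{id}
\frac{\mathrm d}{\mathrm dt}\int\theta|v|^2+2\int\theta|\nabla v|^2
=\int|v|^2(\Delta\theta+\partial_1\theta+w\cdot\nabla\theta)\\
-2\int F:\nabla(\theta v)+2\int(q_0+\partial_th)\,v\cdot\nabla\theta .
\end{multline}
The field $\partial_th\nabla h-h\nabla\partial_th$ is solenoidal for $|x|>3/4$. It is $O(|x|^{-3})$ and so has no flux. Hence it is orthogonal to $\nabla\theta$, and
\[
\int\partial_th\,v\cdot\nabla\theta=H'-\int h\nabla\theta\cdot\partial_t(v+\nabla h),\qquad H=\int h\Big(v+\frac12\nabla h\Big)\cdot\nabla\theta .
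\]
By \eqref{h} and $m\le\Lambda$, we have $|H|\le CR^{-1/2}\Lambda^2$ and $\|\nabla(h\nabla\theta)\|\le Cm/R$. On the support of $\nabla\theta$,
\[
\partial_t(v+\nabla h)=\Delta v-\partial_1v+\D G-\nabla q_0 .
\]
With $\Pi=\|w\otimes v\|_{2R}+\|F\|_{2R}+\|q_0\|_{L^2(B_{2R}\setminus B_1)}$, it follows that
\[
\Big|\int h\nabla\theta\cdot\partial_t(v+\nabla h)\Big|\le\frac{Cm}R\big(\|\nabla v\|_{2R}+\Lambda+\Pi\big).
\]
By \eqref{id}, the function $e=\int\theta|v|^2-2H$ therefore satisfies
\[
e'+\frac eR+\int\theta|\nabla v|^2\le\frac CRJ,
\]
where
\[
J=\Lambda\Pi+R\|F\|_{2R}^2+\|v\|_{L^2(P)}^2+m\big(\|\nabla v\|_{2R}+\Lambda\big)+R^{-1/2}\Lambda^2 .
\]
Since $e$ is bounded on $(-\infty,0)$, integration from $-\infty$ gives $e\le C\av J_R$. We also have $e\ge-CR^{-1/2}\Lambda^2$, so integration over $(t-R,t)$ gives the same bound for $\int_{t-R}^t\int\theta|\nabla v|^2$. Thus $E_v(R)\le C\av J_R$. The estimate \eqref{EE} now follows from \eqref{mn} and Lemmas \ref{up} and \ref{pr}.
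\end{proof}

\section{Ancient solutions at small Reynolds numbers}

Let $u$ be as in Theorem \ref{main}, with $\kappa\le\kappa_0$, and let $u_\infty$ be given by Theorem \ref{limit}. Choose $d_0$, $d$ with $B_{d_0}\subset\Ob\subset B_d$. After a scaling and a rotation, we may assume that $u_\infty=e_1$ and
\[
B_{\ep d_0/d}\subset\Ob\subset B_\ep,\qquad\ep\le2d\lambda_0 .
\]
The field $w=u-e_1$ satisfies $|w|\le3\kappa\le1/20$ outside some disk. We set $\delta=|\log\ep|^{-1/2}$, which is as small as we wish if $\lambda_0=\lambda_0(\Omega)$ is small.

Take a radial function $\chi_\ep$, equal to $1$ on $B_\ep$ and vanishing outside $B_{\sqrt\ep}$, such that $|\nabla^j\chi_\ep|\le C\delta^2|x|^{-j}$ for $j=1,2$. For solenoidal $\varphi$, let $T_\ep\varphi=\nabla^\perp(\chi_\ep\psi_\varphi)$. Since $|\psi_\varphi|\le|x|\sup|\varphi|$, we have
\begin{equation}\label{lift}
|T_\ep e_1|\le C,\qquad\|T_\ep\varphi\|_{H^1(\R)}\le C\delta\|\varphi\|_{H^2(B_{1/2})} .
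\end{equation}

\subsection{Smallness of the solution}

\begin{prop}\label{small}
Let $\rho\ge1$ be any number such that $|w|\le1/20$ for $|x|\ge\rho$. Then
\[
E_w(R)\le C\delta R\quad\text{for }R\ge\bar R=\max\{16\rho,\delta^{-1/2}\}.
\]
\end{prop}

\begin{proof}
The field $v=w+T_\ep e_1$ vanishes on $\Ob$ and solves \eqref{lin} with
\[
F=-\nabla T_\ep e_1+u\otimes T_\ep e_1 .
\]
Since $v=0$ on $B_{\ep d_0/d}$, the Poincar\'e inequality gives $\|v\|_{\sqrt\ep}\le\delta\|\nabla v\|_{\sqrt\ep}$ for small $\ep$. By \eqref{lift}, for $r\ge1$,
\begin{equation}\label{F}
r\av{\|F\|^2}_r\le C\delta^2(r+E_v(r)),\qquad E_{v-w}(r)\le C\delta^2r .
\end{equation}
On $\Gamma$ we have $x_1/8-|x_2|/4\le-|x|/12$. So \eqref{cone} implies $|\curl v|\le Ce^{-|x|/24}$ on $\Gamma\setminus B_{8\rho}$. Hence \eqref{H2} holds whenever $R\ge\bar R$ and $\Lambda^2\ge\delta R$, for then $R$ is large and $\Lambda^2\ge1/R$. By \eqref{F}, it suffices to prove that
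\begin{equation}\label{goal}
E_v(R)\le\delta R\quad\text{for }R\ge\bar R .
\end{equation}

We first prove \eqref{goal} for $R$ large depending on $u$. Set
\[
\Lambda(R)^2=\sup_{r\ge R}(R/r)^{5/4}\big(E_v(r)+\delta r\big).
\]
By Theorem \ref{limit} and \eqref{F}, $\Lambda=\Lambda(R)$ is finite and \eqref{H1} holds for large $R$. We have $\|w\otimes v\|_{4R}\le C\kappa\Lambda+C_u$ and $\Lambda^2\ge\delta R$. If $\kappa$ and $\delta$ are smaller than an absolute constant, \eqref{EE} gives
\[
E_v(R)\le C(\kappa+\delta+R^{-1/4})\Lambda^2+C_u\Lambda\le\tfrac14\Lambda(R)^2
\]
for all large $R$. Since $\Lambda(R)^2R^{-5/4}$ is non-increasing, it follows that $\Lambda(R)^2\le\frac14\Lambda(R)^2+\delta R$. This proves \eqref{goal} for large $R$.

Now let $R\ge\bar R$, and suppose that $E_v(r)\le\delta r$ for all $r\ge2R$. Since $E_v$ is non-decreasing, $E_v(r)\le2\delta r$ for $r\ge R$, and so $E_w(r)\le C\delta r$. Thus \eqref{H1} holds with $\Lambda^2=2\delta R$. By \eqref{EE}, \eqref{cubic} and \eqref{F},
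\[
E_v(R)\le C(\delta^{1/2}+\delta+R^{-1/4})\,\delta R\le\delta R .
\]
No constant here depends on $u$. Descending induction over dyadic intervals proves \eqref{goal}.
\end{proof}

The next lemma converts this energy bound into a pointwise bound.

\begin{lem}\label{point}
Let $\rho\ge2$ and $\sigma\le1$. If $E_w(2\rho)\le\sigma\rho$, then $|w|\le C\sqrt\sigma$ for $\rho/2\le|x|\le\rho$.
\end{lem}

\begin{proof}
Let $D=\{\rho/4<|x|<2\rho\}$ and
\[
M=\rho^{-1}\sup_{x\in D,\ t<0}\operatorname{dist}(x,\partial D)|w(x,t)| .
\]
Take $(x_0,t_0)$ at which at least half of this supremum is attained. Set $r=\operatorname{dist}(x_0,\partial D)/2$ and $V=M\rho/r$. Then $|w|\le V$ on $B_r(x_0)$ for all $t$, and $|w(x_0,t_0)|\ge V/4$.

Define $\tau$ by $1/\tau=(1+V)/r+1/r^2$, and let $Q=B_r(x_0)\times(t_0-\tau,t_0)$. Since $\D u=0$, the drift enters the energy inequality for powers of $|\omega|$ only through $u\cdot\nabla\eta$, where $\eta$ is the cut-off function. On $Q$, each of $|u\cdot\nabla\eta|$, $|\nabla\eta|^2$ and $|\partial_t\eta|$ is bounded by a multiple of $1/\tau$. Moser's iteration for \eqref{veq} therefore gives
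\[
\sup_{B_{r/2}(x_0)}|\omega(t_0)|^2\le\frac C{\tau^2}\int_Q\omega^2\le\frac{C\sigma\rho}{\tau^2}.
\]
For $s=\sqrt\tau/2\le r/2$, the localized Biot-Savart law yields
\[
V\le4|w(x_0,t_0)|\le\frac Cs\|w(t_0)\|_{2\rho}+Cs\sup_{B_s(x_0)}|\omega(t_0)|\le C\Big(\frac{\sigma\rho}\tau\Big)^{1/2}.
\]
We square this and multiply by $r^2/\rho^2$. We obtain $M^2\le C\sigma(1+M)$, so that $M\le C\sqrt\sigma$.
\end{proof}

\begin{prop}\label{two}
We have $|w|\le1/20$ for $|x|\ge2$, and $E_w(R)\le C\delta^{1/2}R$ for $R\ge1$.
\end{prop}

\begin{proof}
Suppose that $|w|\le1/20$ for $|x|\ge\rho$ with some $\rho\ge2$. By Proposition \ref{small},
\[
E_w(2\rho)\le C\delta\bar R\le C\delta^{1/2}\rho .
\]
By Lemma \ref{point}, $|w|\le C\delta^{1/4}\le1/20$ for $\rho/2\le|x|\le\rho$. We may thus replace $\rho$ by $\rho/2$, and finitely many repetitions give the first assertion. The second follows from Proposition \ref{small} with $\rho=2$ and the monotonicity of $E_w$.
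\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U=e_1+W$ be the stationary solution of Lemma \ref{st}. It suffices to show that $v=u-U$ vanishes. The field $v$ solves \eqref{lin} with $F=-v\otimes W$. Let $R_0\ge16$ be an absolute constant to be chosen, and set
\[
K^2=\sup_{r\ge R_0}r^{-5/4}E_v(r).
\]
This is finite by Proposition \ref{two} and Lemma \ref{st}. For $R\ge R_0$, we verify the assumptions of Proposition \ref{energy} with $\Lambda^2=K^2R^{5/4}$.

By \eqref{W},
\[
\|F\|_r^2\le C\delta\|v\|_{H^1(B_2)}^2+C\delta\int_{B_r\setminus B_2}\frac{|v|^2}{|x|}\dd x .
\]
Summing over dyadic annuli, we obtain
\begin{equation}\label{F2}
r\av{\|F\|_r^2}_r\le C\delta R_0^{5/4}K^2r^{5/4}\quad\text{for }r\ge R_0 .
\end{equation}
Together with Proposition \ref{two}, this gives \eqref{H1} if $\delta R_0^{5/4}$ is small.

To prove \eqref{H2}, we use the equation for $\zeta=\curl v$,
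\[
\partial_t\zeta-\Delta\zeta+u\cdot\nabla\zeta=-v\cdot\nabla\curl U,
\]
and the two weights
\[
\Theta=(1-\chi(x/4))e^{-\xi\cdot x},\qquad\xi=(1/16,\pm3/32).
\]
Both $u$ and $U$ satisfy \eqref{cone} with $\rho=2$. Considering the regions $|x_2|\le x_1/2$ and $|x_2|\ge x_1/2$ separately, we see that
\[
\Theta\big(\zeta^2+|\nabla\curl U|^2\big)\le Ce^{-c|x|}.
\]
Moreover, $\Delta\Theta+u\cdot\nabla\Theta=(|\xi|^2-u\cdot\xi)\Theta\le-c\Theta$ for $|x|\ge8$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\int\Theta\zeta^2+c\int\Theta\zeta^2\le C\|\nabla v\|_{L^2(B_8)}^2+C\int e^{-c|x|}|v|^2 .
\]
Since $\int\Theta\zeta^2$ is bounded in time, integration from $-\infty$ gives $\int\Theta\zeta^2\le CK^2R_0^{5/4}\le C\Lambda^2$. At each point of $\Gamma\setminus B_8$, one of the two weights is at least $e^{c|x|}$. This proves \eqref{H2} if $R_0$ is large.

By \eqref{EE}, \eqref{cubic}, \eqref{F2} and Proposition \ref{two},
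\[
E_v(R)\le C\big(\delta^{1/4}+\delta R_0^{5/4}+R_0^{-1/4}\big)K^2R^{5/4}\quad\text{for }R\ge R_0 .
\]
We fix $R_0$ large and then take $\delta$ small. It follows that $K^2\le K^2/2$. Thus $u=U$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $t_n\to\infty$. A subsequence of $u(x,t+t_n)$ converges locally uniformly in $\overline\Omega\times(-\infty,0]$ to a bounded ancient solution. By \eqref{fw}, the limit tends to $u_\infty$ as $|x|\to\infty$, uniformly in $t$. By Theorem \ref{main}, it is the stationary solution with this limit. Thus $u(t)$ converges to it locally uniformly, and by \eqref{fw} the convergence is uniform in $\Omega$.
\end{proof}

\appendix

\section{The stationary solution}

The following lemma is a version of the theorem of Finn and Smith \cite{FS2}. We include a proof because we need constants which are independent of the direction of the stream. We use the notation $T$, $T_\ep$ and $\delta$ of Sections 3 and 4.

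\begin{lem}\label{st}
Let $\Ob\subset B_\ep$, where $\ep$ is smaller than an absolute constant. There exists a stationary solution $U=e_1+W$ of \eqref{NS}, bounded together with its first and second derivatives, such that $\nabla W\in L^2$ and
\begin{equation}\label{W}
\|W\|_{L^4(B_2)}+\sup_{|x|\ge2}|x|^{1/2}|W(x)|\le C\delta^{1/2}.
\end{equation}
\end{lem}

We measure the decay by
\[
\varrho(x)=1+\inf_{t\ge0}\big(|x-te_1|+\sqrt t\big),\qquad[W]=\sup_{x\in\R}\varrho(x)\|W\|_{L^4(B_1(x))}.
\]
The function $\varrho$ is subadditive and Lipschitz, $\varrho\ge c|x|^{1/2}$, and the area of $\{\varrho\le r\}$ is at most $Cr^3$. Hence $\int_{\varrho\le r}\varrho^{-2}\le Cr$ and $\int_{\varrho\ge r}\varrho^{-4}\le C/r$. We split the plane according to whether $\varrho(y)$, $\varrho(x-y)$ or neither is less than $\varrho(x)/2$. This gives
\begin{equation}\label{conv}
\int\varrho(x-y)^{-2}\varrho(y)^{-2}\dd y\le C\varrho(x)^{-1}.
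\end{equation}

The Oseen tensor is $\mathcal E(x)=\int_0^\infty\mathcal K(x-te_1,t)\dd t$, where the Stokes kernel satisfies $|\nabla^j\mathcal K|\le C(|x|+\sqrt t)^{-2-j}$. For $|x|\ge1/2$ we have $|x-te_1|+\sqrt t\ge c(\varrho(x)+|x_1-t|)$, and so
\begin{equation}\label{Os}
|\nabla^j\mathcal E|\le C\varrho^{-1-j}\quad\text{for }|x|\ge1/2,\ j\le2 .
\end{equation}
Locally, convolution with $\mathcal E$ maps $L^2$ into $H^2$.

\begin{prop}\label{bd}
There is a linear operator $\mathcal B$ on solenoidal fields $a\in H^1(B_1)$ such that $z=\mathcal Ba\in H^1_{\mathrm{loc}}(\R)$ is solenoidal, equals $-a$ on $\Ob$, solves $-\Delta z+\partial_1z+\nabla\pi=0$ in $\Omega$, and satisfies
\[
\|\nabla z\|+\delta^{-1/2}[z]\le C\|a\|_{H^1(B_1)} .
\]
\end{prop}

\begin{proof}
By density we may assume that $a$ is smooth. The exterior Oseen problem has a unique solution $z$ vanishing at infinity. Extended by $-a$, it is of the form $z=\mathcal E*\phi$ with a distribution $\phi$ supported in $\Ob$; see \cite{FS1}, \cite[Chapter VII]{Gal}. We test the equation with $z+Ta$. The terms at infinity vanish by \eqref{Os}, and we obtain $\|\nabla z\|\le C\|a\|_{H^1(B_1)}$.

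For smooth solenoidal $\varphi$, the field $\varphi-T_\ep\varphi$ vanishes near $\Ob$. By \eqref{lift},
\[
|\phi(\varphi)|=\Big|\int\big(\nabla z:\nabla T_\ep\varphi+\partial_1z\cdot T_\ep\varphi\big)\Big|\le C\delta\|\nabla z\|\,\|\varphi\|_{H^2(B_{1/2})}.
\]
Taking the columns of $\mathcal E(x-\cdot)$ for $\varphi$, we get $|z|\le C\delta\|\nabla z\|\varrho^{-1}$ for $|x|\ge1$. Taking $\varphi=\int\mathcal E(x-\cdot)f(x)\dd x$ with $f\in C_c^\infty(B_3)$, we get $\|z\|_{L^2(B_3)}\le C\delta\|\nabla z\|$. By the Ladyzhenskaya inequality, $\|z\|_{L^4(B_3)}\le C\delta^{1/2}\|\nabla z\|$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{st}]
Set $\mathcal Q(W,W')=-\mathcal E*\D(W\otimes W')$. We split the convolution into the parts over $B_2(x)$ and over its complement. By \eqref{conv} and \eqref{Os},
\[
\|\mathcal Q(W,W')\|_{H^1(B_1(x))}\le C[W][W']\varrho(x)^{-1}.
\]
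By Proposition \ref{bd}, the map
\[
W\longmapsto\mathcal Q(W,W)+\mathcal B\big(e_1+\mathcal Q(W,W)\big)
\]
is a contraction on a ball $[W]\le C\delta^{1/2}$ for small $\delta$. Its fixed point gives a stationary weak solution $U=e_1+W$ vanishing on $\Ob$. Since $\varrho^{-4}$ is integrable, $W\in L^4$, and hence $\nabla W\in L^2$. The regularity of $U$ and the pointwise bound in \eqref{W} follow from $[W]\le C\delta^{1/2}$ by the local elliptic estimates.
\end{proof}

\end{document}
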